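\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[An obstruction to vortex concentration]{Minimal surfaces on which solutions of the Ginzburg--Landau equations cannot concentrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the self-dual magnetic Ginzburg--Landau equations with bounded energy concentrate on stationary varifolds of codimension 2, and every oriented, embedded, non-degenerate minimal submanifold arises in this way. We prove that in dimension 4 the limits obey a further law, which does not follow from stationarity: if two sheets cross at angles close to those of two complex lines, then their tangent planes are exactly complex. No stability or index bound is assumed. Consequently the converse of the Pigati--Stern theorem is false. Every closed oriented 4-manifold has an open set of metrics with two non-degenerate minimal spheres which are concentration sets, while their union is not. We also show that an entire solution in $\R^4$ with a blow-down close to two transverse complex lines solves the first order vortex equations. The proofs rely on a Dirac system which acts as a diffuse Gauss map.
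\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a closed oriented 4-manifold and let $L\to N$ be a Hermitian line bundle. Given $\eps>0$, a section $u$ of $L$ and a connection $\nabla=d-iA$ with curvature $F=dA$, the self-dual magnetic Ginzburg--Landau energy is the integral of
\begin{equation*}
e=|\nabla u|^2+\eps^2|F|^2+\eps^{-2}w^2,\qquad w=\tfrac12(1-|u|^2).
\end{equation*}
Its critical points $U=(u,A)$ solve
\begin{equation}\label{GL}
\begin{cases}
\eps^2\nabla^*\nabla u=wu,\\
\eps^2d^*F=\mathrm{Im}(\bar u\nabla u).
\end{cases}
\end{equation}
The Jacobian and the stress-energy tensor of $U$ are, in an orthonormal frame,
\begin{equation*}
\J_{kl}=2\,\mathrm{Im}(\overline{\nabla_ku}\,\nabla_lu)+2wF_{kl},\qquad
T_{kl}=e\,\delta_{kl}-2\,\mathrm{Re}(\overline{\nabla_ku}\,\nabla_lu)-2\eps^2F_{kn}F_{ln}.
\end{equation*}
The basic solution is the degree 1 vortex in $\R^2$, which has energy $2\pi$ \cite{Taubes}. We call \emph{planar vortex} its trivial extension to $\R^4$, in any position.

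Pigati and Stern \cite{PS} proved that for solutions with bounded energy, along a subsequence $\eps\to0$, the measures $e/2\pi$ converge to the weight $\mu$ of a stationary integral varifold $V$, and $\J/2\pi$ converges to an integral cycle $\Gamma$ with $|\Gamma|\le\mu$. This is the starting point of a program which uses \eqref{GL} as a substitute for the area functional in codimension 2. A basic question in this program is which stationary varifolds occur as limits. De Philippis and Pigati \cite{DP} showed that every oriented, embedded, non-degenerate minimal submanifold does. When the submanifold bounds a hypersurface, Badran and del Pino \cite{BdP} constructed such solutions with precise asymptotics.

In this paper we show that the answer changes at the simplest singularity of a surface in a 4-manifold, the transverse double point. By a \emph{plane} we mean a 2-dimensional subspace of $\R^4$ with an orientation of its normal space. We identify a pair of planes $\CC=(P_1,P_2)$ with the multiplicity 1 varifold and cycle that it defines. We say that $\CC$ is \emph{complex} if
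\begin{itemize}
\item[(C)] there is an orthogonal complex structure on $\R^4$ for which the normal spaces of $P_1$ and $P_2$ are both positively oriented complex lines.
\end{itemize}
Condition (C) has codimension 2 in the space of pairs, and it forces the two principal angles between $P_1$ and $P_2$ to be equal. Every pair, complex or not, is stationary. Our main result is the following.

\begin{theorem}\label{main}
Every complex pair $\CC_0$ of transverse planes has a neighbourhood $\U$ with the following property. Let $(V,\Gamma)$ be a limit of solutions of \eqref{GL} with bounded energy, on any line bundle over any closed oriented 4-manifold. If a pair $\CC\in\U$ is a tangent cone of $(V,\Gamma)$ at some point, then $\CC$ is complex.
\end{theorem}

It follows that the limits of \eqref{GL} cannot be superposed.

\begin{theorem}\label{example}
Every closed oriented 4-manifold carries a non-empty $C^\infty$-open set of metrics for which there are embedded, non-degenerate minimal spheres $M_1,M_2$, meeting transversally and each bounding an embedded 3-ball, such that $|M_1|+|M_2|$ is not the limit varifold of any sequence of solutions of \eqref{GL}, on any line bundle.
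\end{theorem}

Each of the two spheres alone is a limit, by \cite{BdP,DP}. Thus the results of those papers do not extend to non-degenerate \emph{immersed} minimal surfaces. This differs from the Allen--Cahn equation, for which two lines crossing in $\R^2$ at any angle are a limit of solutions \cite{KLP}. The same proof gives a Liouville theorem.

\begin{theorem}\label{entire}
The neighbourhood $\U$ can be chosen so that every solution of \eqref{GL} in $\R^4$ with quadratic energy growth and with a blow-down in $\U$ satisfies, for some orthogonal complex structure with K\"ahler form $\omega$, the equations of Bradlow \cite{Bradlow}
\begin{equation}\label{bradlow}
\db_Au=0,\qquad F^{0,2}=0,\qquad \eps^2\langle F,\omega\rangle=w.
\end{equation}
Its zero set is a conic.
\end{theorem}

Conversely, Badran \cite[Theorem 2]{Badran} showed that every algebraic curve in $\C^2$ is the zero set of a solution of \eqref{bradlow} with quadratic energy growth. Hence a pair in $\U$ is a blow-down if and only if it is complex.

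Condition (C) is familiar in the presence of a minimizing property. Morgan \cite{Morgan} proved that it characterizes area-minimizing pairs of planes. Badran \cite{Badran} proved that \emph{stable} solutions in $\R^4$ with quadratic energy growth satisfy \eqref{bradlow}, in analogy with a theorem of Micallef \cite{Micallef}; see \cite{BGH} for stable solutions in dimension 3. For arbitrary critical points, the closest result is the theorem of De Philippis, Halavati and Pigati \cite{DHP} on solutions of density 1, which we use below. For minimal surfaces in $\R^4$ with two embedded planar ends, holomorphicity is known in genus zero by a result of Ross quoted in \cite{AP}, and higher genus is studied by Lee \cite{Lee}. Here we assume nothing on the second variation, on the topology of the vortex set, or on the scale at which the crossing is resolved.

The neighbourhood $\U$ is found by compactness and is not explicit. We do not decide whether transverse pairs far from (C) can occur, and we do not address the regularity of general limits with bounded Morse index.

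\medskip
We now collect the known facts that we need. A sequence $U_j$ of solutions with parameters $\eps_j\le1$, on balls $B_{R_j}\subset\R^4$ with metrics $g_j$ and $R_j\to\infty$, is \emph{admissible} if $g_j$ converges to the Euclidean metric in $C^\infty_{\rm loc}$, the energies are locally bounded, $|u_j|\le1$, and
\begin{equation*}
\eps_j|F_j|\le \eps_j^{-1}w_j+o(1)\quad\text{locally uniformly.}
\end{equation*}
On a closed manifold this inequality holds with a constant in place of $o(1)$ \cite[\S4]{PS}, and for entire solutions with quadratic growth it holds with no error \cite[\S4]{DHP}. So dilations of such solutions by large enough factors form admissible sequences. Decreasing $R_j$, we fix positive $\kappa_j\to0$ with $|\partial g_j|\le\kappa_j$. For bounded $y_j$ and $\eps_j\le\rho_j\le1$, the pullbacks $U_j^{y_j,\rho_j}$ under $x\mapsto y_j+\rho_jx$ are again admissible, with $\eps_j/\rho_j$ and $\kappa_j\rho_j$ in place of $\eps_j$ and $\kappa_j$. The following facts hold for admissible sequences.
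\begin{itemize}
\item[(F1)] If $\eps_j\to\eps>0$, a subsequence converges in $C^\infty_{\rm loc}$, up to gauge, to an entire solution. We call it a \emph{diffuse limit}.
\item[(F2)] If $y_j$ and $\rho_j\le\rho_j'$ are bounded, then $\rho_j^{-2}\int_{B_{\rho_j}(y_j)}e_j\le(\rho_j')^{-2}\int_{B_{\rho'_j}(y_j)}e_j+o(1)$.
\item[(F3)] If $\eps_j\to0$, then along a subsequence $e_j\rightharpoonup2\pi\mu$, $T_j\rightharpoonup2\pi\mathsf{P}\mu$ and $\J_j\rightharpoonup2\pi\Gamma$. Here $\mu$ is the weight of a stationary integral varifold $V$, $\mathsf P$ is the projection on its tangent plane, and $\Gamma$ is an integral cycle with $|\Gamma|\le\mu$, viewed as a measure with values in 2-forms. We call $(V,\Gamma)$ a \emph{sharp limit}.
\item[(F4)] An entire solution in $\R^4$ with $0<\lim_{R\to\infty}(\pi R^2)^{-1}\int_{B_R}e\le2\pi$ is a planar vortex.
\end{itemize}
Fact (F1) is elliptic regularity in Coulomb gauge. Facts (F2) and (F3) are the local forms of the monotonicity formula and of the compactness theorem of \cite[\S\S4--6]{PS}; see also \cite[\S4]{DHP}. Fact (F4) is the classification theorem of \cite{DHP} in dimension 4.

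\subsection{The role of spinors}

The Gauss map of an oriented minimal surface in $\R^4$ consists of two holomorphic maps into the sphere, and (C) says that one of them takes the same value on $P_1$ and $P_2$. If the crossing is resolved by a surface close to a conic, that map has small oscillation, so it should be constant. We make this argument work for \eqref{GL} by means of certain spinor fields. They are known in physics as the fermion zero modes generated by supersymmetry, see for instance \cite{DDT}.

Let $\gamma_1,\dots,\gamma_4$ be Hermitian matrices on $\C^4=S^+\oplus S^-$, exchanging $S^+$ and $S^-$, with $\gamma_k\gamma_l+\gamma_l\gamma_k=2\delta_{kl}$. We write $\gamma(v)=v_k\gamma_k$ for vectors, $\gamma(F)=\sum_{k<l}F_{kl}\gamma_k\gamma_l$ for 2-forms, and $\gamma_{kln}$ for the antisymmetrized product. Hermitian products $(\cdot,\cdot)$ are antilinear in the first entry. We trivialize the spinor bundle of $g_j$ by orthonormalizing the coordinate frame, so that a constant $\eta\in\C^4$ satisfies $|\nabla\eta|\le C\kappa|\eta|$. We set
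\begin{equation*}
\Psi_\eta=(\psi_\eta,\lambda_\eta)=(\Pi\eta,\Lambda\eta),\qquad \Pi=\gamma(\nabla u),\quad\Lambda=\eps^{-1}w+i\eps\gamma(F).
\end{equation*}
With $D=\gamma_k\nabla_k$, we define for pairs $\Psi=(\psi,\lambda)$ and $\Psi'=(\psi',\lambda')$
\begin{equation*}
\D=D+M,\qquad M\Psi=\eps^{-1}(u\lambda,\bar u\psi),\qquad c_k(\Psi,\Psi')=(\psi,\gamma_k\psi')-(\lambda,\gamma_k\lambda').
\end{equation*}

\begin{lemma}
For a solution of \eqref{GL} and constant $\eta,\xi\in\C^4$,
\begin{gather}
|\D\Psi_\eta|\le C\kappa\sqrt e\,|\eta|,\qquad|\dv c(\Psi_\eta,\Psi_\xi)|\le C\kappa e\,|\eta||\xi|,\label{dirac}\\
(\Psi_\eta,\Psi_\xi)=\big(\eta,[\,e+i\gamma(\J)-\eps^2{*}(F\wedge F)\gamma_1\gamma_2\gamma_3\gamma_4\,]\xi\big),\label{gram}\\
c_k(\Psi_\eta,\Psi_\xi)=\big(\eta,[-T_{kl}\gamma_l+\tfrac i2\J_{nl}\gamma_{nkl}]\xi\big).\label{current}
\end{gather}
Moreover, if $|\eta|=1$,
\begin{equation}\label{trace}
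q_\eta:=-\tfrac12\sum_kc_k(\Psi_\eta,\Psi_{\gamma_k\eta})=\tfrac12\tr T+(\eta,i\gamma(\J)\eta)=|\psi_\eta|^2+2\eps^{-1}w\,(\eta,\lambda_\eta).
\end{equation}
\end{lemma}

\begin{proof}
From $[\nabla_k,\nabla_l]u=-iF_{kl}u$, $dF=0$ and \eqref{GL} we get
\begin{align*}
\gamma_k\nabla_k\Pi&=-\nabla^*\nabla u-i\gamma(F)u=-\eps^{-1}u\Lambda,\\
\gamma_k\nabla_k\Lambda&=\eps^{-1}\gamma(dw)-i\eps\gamma(d^*F)=-\eps^{-1}\bar u\,\Pi .
\end{align*}
So $\D\Psi_\eta$ only contains the terms in $\nabla\eta$. The map $\tau(\psi,\lambda)=(\psi,-\lambda)$ anticommutes with the Hermitian map $M$, hence $\dv c(\Psi,\Psi')=(\tau\D\Psi,\Psi')+(\tau\Psi,\D\Psi')$. This proves \eqref{dirac}. Identities \eqref{gram} and \eqref{current} are the expansions of $\Pi^*\Pi+\Lambda^2$ and $\Pi^*\gamma_k\Pi-\Lambda\gamma_k\Lambda$ by means of
\begin{gather*}
\gamma_n\gamma_k\gamma_l=\gamma_{nkl}+\delta_{nk}\gamma_l-\delta_{nl}\gamma_k+\delta_{kl}\gamma_n,\qquad
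\gamma(F)^2=-|F|^2+{*}(F\wedge F)\gamma_1\gamma_2\gamma_3\gamma_4,\\
\gamma(F)\gamma_k+\gamma_k\gamma(F)=-F_{nl}\gamma_{nkl},\qquad
\gamma(F)\gamma_k\gamma(F)=-|F|^2\gamma_k+2F_{kn}F_{ln}\gamma_l .
\end{gather*}
Finally, \eqref{trace} follows from $\sum_k\gamma_{nkl}\gamma_k=-2\gamma_n\gamma_l$ for $n\ne l$ and from $\tr T=2|\nabla u|^2+4\eps^{-2}w^2$.
\end{proof}

By \eqref{gram}, the sum of $|\Psi_\eta|^2$ over an orthonormal basis of $\C^4$ is $4e$.

A unit $\eta\in S^\pm$ determines an orthogonal complex structure $J_\eta$ by the rule $\gamma(v+iJ_\eta v)\eta=0$, and all such structures arise in this way. We denote by $\hat\eta$ a unit spinor of the same chirality orthogonal to $\eta$; then $J_{\hat\eta}=-J_\eta$. The equation $\Psi_\eta=0$ is system \eqref{bradlow} for $J_\eta$. To a plane $P$ with oriented orthonormal normal basis $\nu_1,\nu_2$ we associate the orthogonal projection
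\begin{equation*}
p=\tfrac12\big(1+i\gamma(\nu_1)\gamma(\nu_2)\big).
\end{equation*}
Its kernel is the sum of a line in $S^+$ and a line in $S^-$, and $p\eta=0$ means $J_\eta\nu_1=\nu_2$. Thus a pair is complex exactly when $\ker p_1\cap\ker p_2\ne0$. Observe that $\gamma(v)$ commutes with $p$ if $v\in P$, and exchanges the kernel and the range of $p$ if $v\perp P$.

\section{The spinor excess}

Let $U_j$ be admissible and set $Z_j=\{\eps_j^2e_j\ge1/64\}$. This set contains the zeros of $u_j$. We omit the index $j$ from $\Psi_\eta$.

\begin{lemma}\label{decay}
If $\varphi$ is Lipschitz, has compact support and vanishes on $Z_j$, then for unit $\eta$
\begin{equation*}
\int\varphi^2|\Psi_\eta|^2\le C\eps_j^2\int\big(|d\varphi|^2|\Psi_\eta|^2+\kappa_j^2\varphi^2e_j\big).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Phi=\varphi\Psi_\eta$. Since $D$ is skew-adjoint,
\begin{equation*}
\int|\D\Phi|^2=\int|D\Phi|^2+|M\Phi|^2-\big((\gamma_k\nabla_kM)\Phi,\Phi\big).
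\end{equation*}
Outside $Z_j$ we have $|u_j|^2\ge3/4$ and $\eps_j|\nabla u_j|\le1/8$, so the right-hand side is at least $\frac12\eps_j^{-2}\int|\Phi|^2$. Now use \eqref{dirac}.
\end{proof}

In a sharp limit, $Z_j$ converges locally to $\spt\mu$ in the Hausdorff sense. Indeed, by Lemma \ref{decay} the energy tends to zero inside any ball that misses $Z_j$. Conversely, by (F1) the ball $B_{\eps_j}(y)$ has energy at least $c\eps_j^2$ if $y\in Z_j$, and (F2) applies.

For a ball $B=B_\rho(y)$ we define the scale invariant quantities
\begin{equation*}
\|\Psi\|_B^2=\rho^{-2}\int_B|\Psi|^2,\qquad \E_j^\pm(y,\rho)=\min\{\|\Psi_\eta\|_B:\eta\in S^\pm,\ |\eta|=1\}.
\end{equation*}
For unit $\eta,\eta'$ of the same chirality, $|\eta\wedge\eta'|$ is a distance between the lines they span. We claim that for large $j$, if $y\in Z_j$ and $\rho\ge\eps_j$ range in bounded sets, then
\begin{equation}\label{compare}
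|\eta\wedge\eta'|\le C\big(\|\Psi_\eta\|_B+\|\Psi_{\eta'}\|_B\big),\qquad\|\Psi_\eta\|_B\le\|\Psi_{\eta'}\|_B+C|\eta\wedge\eta'|.
\end{equation}
The second inequality follows from (F2). For the first, note that the trace of $\eta\mapsto|\Psi_\eta|^2$ on $S^\pm$ is at least $2|\nabla u_j|^2+2\eps_j^{-2}w_j^2\ge\frac12\tr T_j$. Any limit of rescalings centred on $Z_j$ is non-trivial in $B_1$, so $\rho^{-2}\int_B\tr T_j\ge c$. Hence $\|\Psi_\xi\|_B\ge c$ for some unit $\xi\in S^\pm$. It remains to write $\xi=s\eta+s'\eta'$ with $|s|,|s'|\le|\eta\wedge\eta'|^{-1}$.

We will often apply \eqref{compare} to the minimizing spinors of a chain of overlapping sets of comparable size, and sum the resulting bounds. We refer to this as \emph{chaining}.

\begin{lemma}\label{sharp}
In a sharp limit, $(\Psi_\eta,\Psi_\xi)\rightharpoonup2\pi(\eta,[\mu+i\gamma(\Gamma)]\xi)$. On an open set where $|\Gamma|=\mu$,
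\begin{equation*}
(\Psi_\eta,\Psi_\xi)\rightharpoonup4\pi(p\eta,p\xi)\mu,\qquad c_k(\Psi_\eta,\Psi_\xi)v_k\rightharpoonup-4\pi\big(p\eta,\gamma(\mathsf Pv)\xi\big)\mu
\end{equation*}
for $v\in\R^4$, where $p$ is associated with the tangent plane of $\Gamma$.
\end{lemma}

\begin{proof}
This follows from (F3), \eqref{gram} and \eqref{current}, once we know that $\eps_j^2|F_j\wedge F_j|\rightharpoonup0$. For a unit vector $v$ we have $|F\wedge F|\le C|F||\iota_vF|$ and $2\eps^2|\iota_vF|^2\le e-T(v,v)$. So a weak limit of $\eps_j^2|F_j\wedge F_j|$ is at most $C|v-\mathsf Pv|\mu$. Letting $v$ range over a countable dense set, we see that it vanishes.
\end{proof}

A limit is a \emph{model of chirality $\pm$} if there are a unit $\eta\in S^\pm$ and a $J_\eta$-complex curve $X$, which is a line or a conic with two distinct points at infinity, such that one of the following holds:
\begin{itemize}
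\item the limit is sharp, and $V$ and $\Gamma$ are both given by $X$ with multiplicity 1;
\item the limit is diffuse, $\Psi_\eta=0$, and $X$ is the zero divisor of $u$.
\end{itemize}
The curve $X$ is connected, and it is smooth unless it consists of two transverse lines. Planes and planar vortices are models of both chiralities.

\begin{lemma}\label{one}
Suppose that $U_j$ has a sharp limit whose density is at most 1 in an open set $\Omega$. If $y_j\in Z_j$ converge to a point of $\Omega$ and $\eps_j\le\rho_j\to0$, then every limit of $U_j^{y_j,\rho_j}$ is a planar vortex, or a multiplicity 1 plane with $|\Gamma|=\mu$. In particular $|\Gamma|=\mu$ in $\Omega$.
\end{lemma}

\begin{proof}
By (F2) such a limit has density at most 1 at infinity, and it is non-trivial. If it is diffuse, it is a planar vortex by (F4). If it is sharp, it is a multiplicity 1 plane through the origin, on which $\Gamma$ has constant multiplicity $0$ or $\pm1$. Accordingly, $\E_j^+(y_j,\rho_j)$ tends to $\sqrt2\pi$ if $\Gamma=0$ and to $0$ in all the other cases. It tends to $0$ when $\rho_j=\eps_j$. If it tended to $\sqrt2\pi$ for some $\rho_j$, by continuity it would equal 1 at some intermediate radii, which is impossible. The last statement follows because tangent planes of $(V,\Gamma)$ are limits of this kind.
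\end{proof}

The next lemma identifies the linearization of the fields $\Psi_\eta$ at scales much larger than $\eps$. The one after it deals with scale $\eps$. Both are proved in \S\ref{lemmas}.

\begin{lemma}\label{linear}
Suppose that $U_j$ has a sharp limit given, in an open set $\Omega$, by a $J_\eta$-complex curve $X$ with multiplicity 1. Let $\eta_j\to\eta$ be unit spinors in $S^\pm$, with $\hat\eta_j\to\hat\eta$, and let $t_j\to0$ be positive with $\kappa_j/t_j\to0$. Assume that $\Phi_j=\Psi_{\eta_j}/t_j$ is bounded in $L^2_{\rm loc}(\Omega)$, and that for each compact $K\subset\Omega$ there are $C,\rho_0$ such that, for large $j$,
\begin{equation}\label{camp}
\E_j^\pm(y,\rho)\le Ct_j\rho^{1/2}\qquad\text{for }y\in Z_j\cap K,\ \eps_j\le\rho\le\rho_0.
\end{equation}
Then along a subsequence $\Phi_j-f\Psi_{\hat\eta_j}\to0$ in $L^2_{\rm loc}(\Omega)$, where $f$ is continuous in $\Omega$ and $\bar f$ is holomorphic on the regular part of $X$.
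\end{lemma}

\begin{lemma}\label{liouville}
Let $U$ be an entire solution with $\eps=1$ and quadratic energy growth.
\begin{itemize}
\item[(i)] If $f\ge0$ has polynomial growth and $(-\Delta+|u|^2)f\le0$ weakly, then $f=0$.
\item[(ii)] If $\Psi_\eta=0$ for a unit $\eta\in S^\pm$, then the zero divisor of $u$ is an algebraic curve, whose tangent cone at infinity is the blow-down of $\J/2\pi$.
\item[(iii)] Let $U$ be a model, with spinor $\eta$ and curve $X$. Let $\Phi$ be a pair with the same chiralities as $\Psi_\eta$, such that $\D\Phi=0$, $\int_{B_R}|\Phi|^2$ grows polynomially, and $\|\Phi\|_{B_1(y)}\le C(1+|y|)^{1/2}$ for $y\in X$. Then $\Phi$ is a constant multiple of $\Psi_{\hat\eta}$.
\end{itemize}
\end{lemma}

\section{Proof of the main results}

We use two propositions, which are proved in \S\ref{secH} and \S\ref{secN}. The first says that the excess decays as soon as all blow-ups are models.

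\begin{proposition}\label{holder}
Let $U_j$ be admissible with $\eps_j\to0$, and fix a chirality. Suppose that whenever $y_j\in Z_j\cap B_2$ and $\eps_j\le\rho_j\to0$, every limit of $U_j^{y_j,\rho_j}$ is a model of that chirality. Then there is $C$ such that, for large $j$,
\begin{equation*}
\E_j^\pm(y,\rho)\le C\rho^{1/2}\big(\E_j^\pm(0,2)+\kappa_j\big)\qquad\text{for }y\in Z_j\cap B_1,\ \eps_j\le\rho\le\tfrac12.
\end{equation*}
\end{proposition}

By Lemma \ref{one}, this applies in small balls on which the limit has density at most 1. So \emph{hypothesis \eqref{camp} in Lemma \ref{linear} is automatic when $X$ is smooth in $\Omega$}.

From now on $\CC_0=(P_1,P_2)$ is a complex pair of transverse planes and $\eta_0$ is a unit spinor of pure chirality in $\ker p_1\cap\ker p_2$. The two chiralities play the same role, so we assume $\eta_0\in S^+$. Fix a distance $\mathsf d$ which metrizes the local weak convergence of measures. Given an admissible sequence, we set
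\begin{equation*}
d_j(\rho)=\mathsf d\big((e/2\pi,\J/2\pi)(U_j^{0,\rho}),\CC_0\big)+\eps_j/\rho,
\end{equation*}
a continuous function of $\rho$. The second proposition describes what is seen at the end of a range of scales on which $d_j$ is small.

\begin{proposition}\label{neck}
Let $U_j$ be admissible with sharp limit $\CC_0$. There is $\delta\in(0,1)$ with the following property. If $r_j\to0$ and $d_j\le\delta$ on $[r_j,1]$, then every limit of $U_j^{0,r_j}$ is a model with spinor $\eta_0$, whose curve has tangent cone $\CC_0$ at infinity.
\end{proposition}

Together they give the following regularity estimate at a double point.

\begin{proposition}\label{reg}
Let $U_j$ be admissible with sharp limit $\CC_0$. Then there is $C$ such that, for large $j$,
\begin{equation*}
\E_j^+(y,\rho)\le C\rho^{1/2}\qquad\text{for }y\in Z_j\cap B_1,\ \eps_j\le\rho\le\tfrac12.
\end{equation*}
\end{proposition}

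\begin{proof}
We check the hypothesis of Proposition \ref{holder}, passing to subsequences freely. If $y_j$ tends to a point other than the origin, Lemma \ref{one} applies. Otherwise we translate so that $y_j=0$, and we take $\delta$ from Proposition \ref{neck}. Let $r_j$ be the least number such that $d_j\le\delta$ on $[r_j,1]$. Then $r_j\to0$ and $d_j(r_j)=\delta$.

If $\rho_j\ge r_j$, we apply Proposition \ref{neck} with $\rho_j$ in place of $r_j$. If $\rho_j<r_j$, let $Y$ be a limit of $U_j^{0,r_j}$. It is a model, and so are its dilations. Thus we may assume $\rho_j/r_j\to0$. In this case $Y$ is sharp and its curve contains the origin. If the origin were a singular point, the curve would be a cone, hence equal to $\CC_0$, contradicting $d_j(r_j)=\delta$. So the origin is a smooth point, and we conclude by Lemma \ref{one}.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
Suppose that non-complex pairs $\CC^k\to\CC_0$ are tangent cones of limits $(V^k,\Gamma^k)$ at points $x_k$. Since $\CC^k$ is not complex,
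\begin{equation*}
\sigma_k^2:=\min\big\{4\pi^2(|p^k_1\eta|^2+|p^k_2\eta|^2):\eta\in S^+,\ |\eta|=1\big\}>0 .
\end{equation*}
Choose two radii $s_k'<s_k$ from the sequence which defines the tangent cone, with $\rho_k=s_k'/s_k\le(\sigma_k/k)^2$. Next choose one of the solutions which converge to $(V^k,\Gamma^k)$, and let $U_k$ be its dilation by $1/s_k$ in normal coordinates at $x_k$. If the radii and then the solution are taken far enough along their sequences, then $U_k$ is admissible with sharp limit $\CC_0$ and $\eps_k\le\rho_k$. Moreover $Z_k$ contains a point $y_k\in B_{\rho_k}$, and $\E_k^+(0,\rho_k)\ge\sigma_k/2$ by Lemma \ref{sharp}. Hence
\begin{equation*}
\E_k^+(y_k,2\rho_k)\ge\sigma_k/4\ge k\rho_k^{1/2}/4,
\end{equation*}
which contradicts Proposition \ref{reg}.\qed

\subsection*{Proof of Theorem \ref{example}}
The two planes $\mathrm{span}(e_1,e_2)$ and $\mathrm{span}(e_3,e_4)$ form a complex pair for each of the four choices of orientations. Let
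\begin{equation}\label{planes}
Q_1=\mathrm{span}(e_1,e_2),\qquad Q_2=\mathrm{span}(e_3,e_4+te_1),
\end{equation}
with $t>0$ so small that, for every choice of orientations, $(Q_1,Q_2)$ lies in the interior of the corresponding neighbourhood $\U$. The principal angles of this pair are distinct. Both properties persist for nearby pairs. In Appendix \ref{app} we construct an open set of metrics with spheres $M_1,M_2$ as in the statement, whose tangent planes at a common point $x$ are as close as we wish to \eqref{planes}.

Suppose that $(V,\Gamma)$ is a limit with $V=|M_1|+|M_2|$. By the constancy theorem, $\Gamma$ has constant multiplicity $0$ or $\pm1$ on each sphere. The tangent cone at $x$ is the sharp limit of an admissible sequence, so Lemma \ref{one} excludes multiplicity 0. By Theorem \ref{main} this cone is complex. This is impossible, because its principal angles are distinct.\qed

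\subsection*{Proof of Theorem \ref{entire}}
Suppose that entire solutions with $\eps=1$ have blow-downs $\CC^k\to\CC_0$ and that none of them satisfies \eqref{bradlow}. For the $k$-th solution, translate so that $e(0)\ge1/64$. By compactness of the unit sphere of $S^+$, there is $R_k\ge1$ with $\sigma_k:=\E^+(0,R_k)>0$. Shrink this solution by a factor $s_k$ taken from its blow-down sequence, so large that $\rho_k=R_k/s_k\le\min\{(\sigma_k/k)^2,1/2\}$ and that the resulting sequence has sharp limit $\CC_0$. Then $\E_k^+(0,\rho_k)\ge k\rho_k^{1/2}$, which contradicts Proposition \ref{reg}. So \eqref{bradlow} holds, and the zero set is a conic by Lemma \ref{liouville}(ii).\qed

\section{Proof of Proposition \ref{holder}}\label{secH}

We drop the chirality from the notation. Let $\mathsf N_j=\E_j(0,2)+\kappa_j$ and $a(y)=1-|y|/2$. It suffices to bound
\begin{equation*}
K_j=\mathsf N_j^{-1}\max\big\{a(y)^{3/2}\rho^{-1/2}\E_j(y,\rho):y\in Z_j,\ \eps_j\le\rho\le a(y)\big\}.
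\end{equation*}
Suppose that $K_j\to\infty$ along a subsequence. Let $(y_j,\rho_j)$ attain the maximum, let $t_j=\E_j(y_j,\rho_j)$, and let $\eta_j$ attain the minimum which defines $t_j$. Since $\E_j(y,\rho)\le2\mathsf N_j/\rho$, we have $\rho_j/a(y_j)\to0$. Also $t_j\ge K_j\kappa_j\rho_j$.

We pass to the rescaled sequence $U_j^{y_j,\rho_j}$ without changing notation. Then $\kappa_j/t_j\to0$, $\E_j(0,1)=t_j$, and by maximality, for every $R$ and all large $j$,
\begin{equation}\label{rescaled}
\E_j(y,\rho)\le2t_j\rho^{1/2}\qquad\text{for }y\in Z_j\cap B_R,\ \eps_j\le\rho\le R.
\end{equation}
A subsequence converges to a model, with spinor $\eta$ and curve $X$. Hence $t_j\to0$, and by \eqref{compare} we may assume $\eta_j\to\eta$. Let $\Phi_j=\Psi_{\eta_j}/t_j$. Chaining \eqref{rescaled} from $B_1$ up to $B_R$, and then down to $B_1(y)$, we find for large $j$
\begin{equation}\label{growth}
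\|\Phi_j\|_{B_R}\le CR^{1/2},\qquad\|\Phi_j\|_{B_1(y)}\le C(1+|y|)^{1/2}\quad\text{for }y\in Z_j\cap B_R,
\end{equation}
with $C$ independent of $R\ge1$.

We claim that along a subsequence $\Phi_j-f\Psi_{\hat\eta_j}\to0$ in $L^2(B_1)$ for a constant $f$. If the model is sharp, Lemma \ref{linear} gives this convergence with a continuous function $f$ such that $\bar f$ is holomorphic on the regular part of $X$. By \eqref{growth}, $f=O(|x|^{1/2})$ on $X$. Each end of $X$ is a punctured disc whose coordinate has size $1/|x|$, so $\bar f$ extends across the punctures. It is therefore constant on each irreducible component, and it is constant on $X$ because $X$ is connected. If the model is diffuse, \eqref{dirac} and elliptic estimates show that a subsequence of $\Phi_j$ converges in $L^2_{\rm loc}$ to a solution of $\D\Phi=0$. The claim then follows from \eqref{growth} and Lemma \ref{liouville}(iii).

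Now the spinor $\xi_j=\eta_j-t_jf\hat\eta_j$ satisfies $|\xi_j|\ge1$ and $\|\Psi_{\xi_j}\|_{B_1}=o(t_j)$. This contradicts $\E_j(0,1)=t_j$.\qed

\section{Proof of Proposition \ref{neck}}\label{secN}

The first part of the argument is a growth and decay analysis on annuli, in the spirit of \cite{AA}. Fix $\theta\in(0,1/10)$ so small that the closures of the sectors $\Omega_\alpha=\{\dist(x,P_\alpha)<\theta|x|\}$, $\alpha=1,2$, meet only at the origin. Set $A_\rho=B_{2\rho}\setminus B_{\rho/2}$ and $A^\alpha_\rho=A_\rho\cap\Omega_\alpha$. Squared norms on these sets are normalized by $\rho^{-2}$, as for balls.

If $\delta$ is small, the following hold whenever $j$ is large, $\rho\le1$ and $d_j(\rho)\le\delta$.
\begin{itemize}
\item[(a)] In $B_{4\rho}$, each of the sets $Z_j$ and $\CC_0$ lies within distance $\theta\rho/100$ of the other.
\item[(b)] If $y\in Z_j$ and $|y|=\rho$, then $u_j$ has a zero in $B_{C\eps_j}(y)$. If $u_j(y)=0$, then $\nabla u_j(y)$ has real rank 2, with both singular values at least $c/\eps_j$.
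\item[(c)] If $y\in Z_j\cap\Omega_\alpha$ and $|y|=\rho$, then $\eps_j|\psi_\eta(y)|\le C\big(\|\Psi_\eta\|_{A^\alpha_\rho}+\kappa_j\rho\big)$ for all unit $\eta\in S^\pm$.
\end{itemize}
Arguing by contradiction, it suffices to verify these along sequences with $j\to\infty$ and $d_j(\rho)\to0$. Then (a) is Hausdorff convergence, and (b) is Lemma \ref{one} at scale $\eps_j$. For (c), Proposition \ref{holder} and chaining bound $\|\Psi_\eta\|_{B_{\eps_j}(y)}$ by the right-hand side, and elliptic estimates for \eqref{dirac} give the pointwise bound. By (a), we can also chain along the sets $A^\alpha_\rho$.

We consider the functions
\begin{equation*}
\mathcal E_j(\rho)=\min\{\|\Psi_\eta\|_{A^\alpha_\rho}:\eta\in S^\pm,\ |\eta|=1\},\qquad\mathcal S_j(\rho)=\|\Psi_{\eta_0}\|_{A_\rho},
\end{equation*}
where $\alpha$ and the chirality are arbitrary but fixed.

\begin{lemma}\label{annuli}
There is $L>1$ such that the following hold if $j\ge L$, $\rho\le1/L$ and $d_j(\rho)\le1/L$.
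\begin{itemize}
\item[(i)] If $\mathcal E_j(s\rho)\le\max\{s^{-3/4},s^{3/4}\}\,\mathcal E_j(\rho)$ for all $s\in[1/L,L]$, then $\mathcal E_j(\rho)\le L\kappa_j\rho$.
\item[(ii)] If $\mathcal S_j(s\rho)\le\max\{s^{-3/2},s^{-1/2}\}\,\mathcal S_j(\rho)$ for all $s\in[1/L,L]$, then $\mathcal S_j(\rho)\le L\kappa_j\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that one of the statements fails along a sequence $L\to\infty$, and rescale so that $\rho=1$. We obtain an admissible sequence with sharp limit $\CC_0$. Let $t_j=\mathcal E_j(1)$ in case (i) and $t_j=\mathcal S_j(1)$ in case (ii). Then $t_j\to0$ and $\kappa_j/t_j\to0$.

(i) Let $\eta_j$ attain $\mathcal E_j(1)$. By chaining, $\Phi_j=\Psi_{\eta_j}/t_j$ satisfies $\|\Phi_j\|_{A^\alpha_s}\le C\max\{s^{-3/4},s^{3/4}\}$ for each $s$ and large $j$. Lemma \ref{linear} in $\Omega_\alpha$ gives a holomorphic function $\bar f$ on $P_\alpha\setminus\{0\}$ with the same bound. Its Laurent series reduces to the constant term. As in \S\ref{secH}, the spinor $\eta_j-t_jf\hat\eta_j$ contradicts the minimality of $\eta_j$.

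(ii) We apply Lemma \ref{linear} in $\R^4\setminus\{0\}$ to $\Phi_j=\Psi_{\eta_0}/t_j$. Write the points of $P_\alpha$ as $zv_\alpha$, with $|v_\alpha|=1$ and $z\in\C$ acting through $J_{\eta_0}$. The assumed bound forces $\bar f=b_\alpha/z$ on $P_\alpha$, for some constants $b_\alpha$. Let $\varphi$ be a radial cut-off equal to 1 near the origin and let $\xi\in S^-$. By \eqref{dirac}, which holds across the origin,
\begin{equation*}
\Big|\int c_k(\Phi_j,\Psi_\xi)\,\partial_k\varphi\Big|\le C\kappa_j/t_j\to0.
\end{equation*}
Set $\ell(v)=(\hat\eta_0,\gamma(v)\xi)$. Since $\gamma(J_{\eta_0}v)\hat\eta_0=-i\gamma(v)\hat\eta_0$, this form is complex linear, and every complex linear form is obtained for some $\xi$. By Lemma \ref{sharp} the limit of the above integral is $-4\pi$ times
\begin{equation*}
\sum_\alpha\int_{P_\alpha}\frac{b_\alpha}{z}\,\ell(\nabla\varphi)=-2\pi\,\ell(b_1v_1+b_2v_2).
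\end{equation*}
Thus $b_1v_1+b_2v_2=0$. As $v_1,v_2$ are linearly independent over $\C$, we get $b_1=b_2=0$. Hence $\Phi_j\to0$ in $L^2(A_1)$, which contradicts $\|\Phi_j\|_{A_1}=1$.
\end{proof}

We require $\delta\le1/L$. We also take $\delta$ so small that no cycle $n_1P_1+n_2P_2$ with integers $(n_1,n_2)\ne(1,1)$ is within distance $\delta$ of $\CC_0$. The rest of the proof has four steps.

\medskip\noindent
\emph{Step 1: the planes do not drift.} Let $\varpi(\rho)=(r_j/\rho)^{3/4}+\rho^{3/4}$, and let $\rho$ maximize $\mathcal E_j/\varpi$ on $[r_j,1]$. If $\rho\in[Lr_j,1/L]$, the hypothesis of Lemma \ref{annuli}(i) holds, and the maximum is at most $L\kappa_j$. Otherwise $\varpi(\rho)\ge L^{-3/4}$. In both cases $\mathcal E_j\le C\varpi$ on $[r_j,1]$.

By chaining, the minimizing spinors at the scales $Rr_j$ and $s$ are at distance at most $C(R^{-3/4}+s^{3/4})$, for fixed $R\ge1$ and $s<1$. As $j\to\infty$, the one at scale $s$ approaches the line $\ker p_\alpha\cap S^\pm$. We then let $s\to0$.

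From now on we work with the rescaled sequence $U_j^{0,r_j}$, and $o(1)$ denotes a quantity which tends to zero as $j\to\infty$, uniformly for bounded $R$. We have proved, for both chiralities, that
\begin{equation}\label{tilt}
\|\Psi_\xi\|_{A^\alpha_R}\le CR^{-3/4}+o(1)\qquad\text{for }R\ge1\text{ and all unit }\xi\in\ker p_\alpha.
\end{equation}

\medskip\noindent
\emph{Step 2: the height.} We claim that, for $R\ge4$,
\begin{equation}\label{height}
R^{-2}\int_{A_R}\dist(x,\CC_0)^2e_j\le CR^{1/2}+o(1).
\end{equation}
Let $\nabla^Tu_j$ be the part of $\nabla u_j$ along $P_\alpha$. For $\xi\in\ker p_\alpha$, the component of $\psi_\xi$ in $\ker p_\alpha$ is $\gamma(\nabla^Tu_j)\xi$. The sum of its squared norms over an orthonormal basis of $\ker p_\alpha$ is $2|\nabla^Tu_j|^2$. So (b), (c) and \eqref{tilt} show that, on bounded subsets of $\Omega_\alpha\setminus B_1$, the zero set of $u_j$ is a smooth surface whose tangent plane at $y$ makes an angle at most $C|y|^{-3/4}+o(1)$ with $P_\alpha$.

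Fix $R_0$ such that this angle is less than $1/10$ for $|y|\ge R_0$. Starting from a zero $y$, we follow the tangential part of $-x$ along the surface until we reach $\partial B_{R_0}$. By (a) the path stays in $\Omega_\alpha$, and $|x|$ decreases along it at a rate at least $1/2$ with respect to arc length. Integrating the angle, we get $\dist(y,P_\alpha)\le C|y|^{1/4}+o(1)$. By (b), for large $j$ the set $Z_j\cap B_{4R}$ lies within distance $C_1R^{1/4}$ of $\CC_0$. We now sum Lemma \ref{decay} over a basis of $\C^4$, with $\varphi$ equal to $(\dist(x,\CC_0)-C_1R^{1/4})_+$ times a cut-off function adapted to $B_{2R}\subset B_{4R}$. Since $|d\varphi|\le C$, this gives \eqref{height}.

Outside the sectors we have $|x|\le C\dist(x,\CC_0)$. So \eqref{tilt} and \eqref{height} imply
\begin{equation}\label{rough}
\mathcal S_j(R)\le CR^{-3/4}+o(1).
\end{equation}
Next, in $\Omega_\alpha$ write $x=x'+x''$ with $x'\in P_\alpha$ and $x''\perp P_\alpha$. Then $\gamma(x')\eta_0\in\ker p_\alpha$, while $|\Psi_{\gamma(x'')\eta_0}|^2\le4|x''|^2e_j$. Therefore the field $x\mapsto\Psi_{\gamma(x)\eta_0}(x)$ satisfies
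\begin{equation}\label{moment}
\|\Psi_{\gamma(x)\eta_0}\|_{A_R}\le CR^{1/4}+o(1).
\end{equation}

\medskip\noindent
\emph{Step 3: faster decay of $\Psi_{\eta_0}$.} Fix $\sigma\in(0,1)$, let $\varpi(R)=R^{-3/2}+\sigma R^{-1/2}$, and let $R$ maximize $\mathcal S_j/\varpi$ on $[1,\sigma^{-4}]$. If $R\in[L,\sigma^{-4}/L]$, Lemma \ref{annuli}(ii) shows that the maximum is $o(1)$. If $R\le L$, it is at most $CL^{3/2}$. If $R\ge\sigma^{-4}/L$, it is at most $CL^{1/4}+o(1)$, by \eqref{rough}. These bounds do not depend on $\sigma$. Letting $j\to\infty$ and then $\sigma\to0$, we find
\begin{equation}\label{fast}
\mathcal S_j(R)\le CR^{-3/2}+o(1).
\end{equation}

\medskip\noindent
\emph{Step 4: the limit is holomorphic.} Let $\varphi_R\ge0$ be a cut-off equal to 1 in $B_R$, supported in $B_{2R}$, with $|d\varphi_R|\le C/R$. We test the second inequality of \eqref{dirac}, for $\eta=\eta_0$ and $\xi=\gamma_l\eta_0$, with the function $x_l\varphi_R$, and we sum over $l$. By \eqref{trace}, \eqref{moment} and \eqref{fast},
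\begin{equation}\label{vanish}
\Big|\int\varphi_R\,q_{\eta_0}\Big|\le CR\,\|\Psi_{\eta_0}\|_{A_R}\|\Psi_{\gamma(x)\eta_0}\|_{A_R}+o(1)\le CR^{-1/4}+o(1).
\end{equation}

Suppose first that the limit is sharp. Then $q_{\eta_0}\rightharpoonup2\pi(\mu-\langle\omega,\Gamma\rangle)$, where $\omega$ is the K\"ahler form of $J_{\eta_0}$. This measure is non-negative by Wirtinger's inequality, so it vanishes by \eqref{vanish}. Hence $|\Gamma|=\mu$ and $\Gamma$ is a positive holomorphic chain \cite{King}. It has quadratic area growth, so it is algebraic \cite{Stolzenberg}.

Suppose now that the limit is diffuse, and dilate so that $\eps=1$. Applying $D$ to $D\lambda_{\eta_0}=-\bar u\psi_{\eta_0}$, we see that the bounded real function $m=(\eta_0,\lambda_{\eta_0})$ satisfies
\begin{equation*}
(-\Delta+|u|^2)m=|\psi_{\eta_0}|^2.
\end{equation*}
Lemma \ref{liouville}(i), applied to the negative part of $m$, gives $m\ge0$. Then \eqref{trace} and \eqref{vanish} give $\psi_{\eta_0}=0$. It follows that $u\lambda_{\eta_0}=0$ and $D\lambda_{\eta_0}=0$. So $\lambda_{\eta_0}$ is harmonic and vanishes on an open set, and we conclude that $\Psi_{\eta_0}=0$. By Lemma \ref{liouville}(ii), the zero divisor is algebraic.

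In both cases the tangent cone at infinity of the algebraic curve is supported on $P_1\cup P_2$, by \eqref{height}. It is within distance $\delta$ of $\CC_0$, so it equals $\CC_0$. The curve is therefore a conic with two distinct points at infinity.\qed

\section{Proofs of Lemmas \ref{linear} and \ref{liouville}}\label{lemmas}

\subsection{Proof of Lemma \ref{linear}}
We work on compact subsets of $\Omega$. Let $B=B_\rho(y)$, with $y\in Z_j$ and $\eps_j\le\rho\le\rho_0$, and let $\eta_B$ attain the excess in $B$. For $\rho=\rho_0$, the $L^2$ bound and \eqref{compare} give $|\eta_B\wedge\eta_j|\le Ct_j$. By \eqref{camp} and chaining, the same holds for all $\rho$. So $\eta_B$ is proportional to $\eta_j-t_jf_B\hat\eta_j$, where
\begin{equation}\label{fB}
|f_B|\le C,\qquad\|\Phi_j-f_B\Psi_{\hat\eta_j}\|_B\le C\rho^{1/2},\qquad|f_B-f_{B'}|\le C\rho^{1/2}\quad\text{if }B'\subset B.
\end{equation}
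Here $B'$ is any other ball of the same kind. The functions $f_j(y)=f_{B_{\eps_j}(y)}$ on $Z_j$ thus satisfy $|f_j(y)-f_j(y')|\le C(|y-y'|+\eps_j)^{1/2}$. A subsequence converges to a locally $C^{0,1/2}$ function $f$ on $X$, which we extend to a locally $C^{0,1/2}$ function in $\Omega$.

Given a small $s>0$, we cover the $s$-neighbourhood of a compact part of $X$ by $Cs^{-2}$ balls of radius $3s$ centred on $Z_j$. By \eqref{fB}, the integral of $|\Phi_j-f\Psi_{\hat\eta_j}|^2$ over their union is at most $Cs+o(1)$. Away from the $s$-neighbourhood of $X$, both $\Phi_j$ and $\Psi_{\hat\eta_j}$ tend to zero in $L^2_{\rm loc}$, by Lemma \ref{decay}. This proves the convergence.

Finally, let $\xi\in S^\mp$. By \eqref{dirac}, $\dv c(\Phi_j,\Psi_\xi)\to0$ in $L^1_{\rm loc}$. On $X$ we have $p\hat\eta=\hat\eta$. So Lemma \ref{sharp} gives, for $\varphi\in C_c^\infty(\Omega)$,
\begin{equation*}
0=\int_X\bar f\,\ell(\mathsf P\nabla\varphi)\,d\mu=-i\int_X\bar f\,d\varphi\wedge d\ell,\qquad\ell(v)=(\hat\eta,\gamma(v)\xi).
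\end{equation*}
As in Lemma \ref{annuli}, $\ell$ is an arbitrary $J_\eta$-complex linear form. Near a regular point of $X$ we can take it to be a holomorphic coordinate. Then $\bar f$ is holomorphic by Weyl's lemma.\qed

\subsection{Proof of Lemma \ref{liouville}}
By monotonicity, $\int_{B_R(y)}e\le CR^2$ for all $y$ and $R$. All covariant derivatives of $u$ and $F$ are bounded. For a fixed large $R_0$, it follows that $|u|^2\ge1/2$ on at least half of every ball of radius $R_0$.

\medskip
(i) By the Poincar\'e inequality on these balls, for any cut-off $\varphi$,
\begin{equation*}
\int\varphi^2f^2\le C\int|d(\varphi f)|^2+|u|^2\varphi^2f^2\le C\int|d\varphi|^2f^2 .
\end{equation*}
So $\int_{B_R}f^2\le CR^{-2}\int_{B_{2R}}f^2$. Iterating, and using the polynomial growth, we get $f=0$.

\medskip
(ii) The section $u$ is holomorphic. If $X$ is its divisor, the Poincar\'e--Lelong formula and the definition of $\J$ give
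\begin{equation}\label{PL}
2\pi[X]=F+i\partial\db\log|u|^2,\qquad\J=F+i\partial\db|u|^2 .
\end{equation}
In particular $\Delta\log|u|\ge-C$. Also $\log|u|\le0$ everywhere, and $\log|u|\ge-1$ somewhere in each ball of radius $R_0$. The mean value inequality yields
\begin{equation}\label{log}
\int_{B_1(y)}\big|\log|u|\big|\le C\qquad\text{for all }y.
\end{equation}
The set $\{e\ge1/64\}\cap B_R$ is covered by $CR^2$ unit balls. Outside it, the function $G=\log|u|^2+1-|u|^2$ satisfies $|G|\le Cw^2$. Hence $\int_{B_R}|G|\le CR^2$ for $R\ge1$. By \eqref{PL} we have $2\pi[X]-\J=i\partial\db G$. So $X$ has quadratic area growth and has the same blow-downs as $\J/2\pi$. It is algebraic by \cite{Stolzenberg}.

\medskip
(iii) Choose coordinates in which $J_\eta$ is the standard complex structure. For $\alpha=1,2$ put
\begin{equation*}
a_\alpha=\tfrac12(\gamma_{2\alpha-1}+i\gamma_{2\alpha}),\qquad\partial_\alpha=\nabla_{2\alpha-1}-i\nabla_{2\alpha},\qquad\db_\alpha=\nabla_{2\alpha-1}+i\nabla_{2\alpha}.
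\end{equation*}
Then $a_\alpha\eta=0$, $D=a_\alpha\partial_\alpha+a_\alpha^*\db_\alpha$, and we may take $\hat\eta=a_1^*a_2^*\eta$. Write
\begin{equation*}
\Phi=(\psi_1a_1^*\eta+\psi_2a_2^*\eta,\ \lambda_0\eta+\lambda_2\hat\eta).
\end{equation*}
The equation $\D\Phi=0$ reads
\begin{equation}\label{components}
\begin{aligned}
\partial_1\psi_1+\partial_2\psi_2&=-u\lambda_0,&\qquad\db_1\lambda_0-\partial_2\lambda_2&=-\bar u\psi_1,\\
\db_1\psi_2-\db_2\psi_1&=-u\lambda_2,&\db_2\lambda_0+\partial_1\lambda_2&=-\bar u\psi_2.
\end{aligned}
\end{equation}
By elliptic estimates, $\Phi$ and its derivatives grow polynomially, and $|\Phi|\le C(1+|x|)^{1/2}$ on $X$. Since $\partial_\alpha\bar u=0$, system \eqref{components} gives $\Delta\lambda_0=|u|^2\lambda_0$. So $\lambda_0=0$, by (i) applied to $|\lambda_0|$.

Set $h=\bar\lambda_2$, $\chi_1=-\bar\psi_2$ and $\chi_2=\bar\psi_1$. Then $\chi_1,\chi_2$ are sections of $L^{-1}$, and \eqref{components} becomes
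\begin{equation}\label{koszul}
\db_\alpha h=u\chi_\alpha,\qquad\db_1\chi_2=\db_2\chi_1,\qquad\partial_1\chi_1+\partial_2\chi_2=\bar uh .
\end{equation}
The restriction of $h$ to $X$ is holomorphic and is $O(|x|^{1/2})$. As in \S\ref{secH}, it is constant. On the spinors of the chirality of $\eta$, the Hermitian map $\Lambda$ has trace $2w$ and annihilates $\eta$, so $\Lambda\hat\eta=2w\hat\eta$. Thus the solution $\Psi_{\hat\eta}$ has $h=2w$, which equals 1 on $X$. Subtracting a multiple of it, we may assume that $h=0$ on $X$. We must show that $\Phi=0$.

By \eqref{koszul}, in a neighbourhood of each ball $\overline{B_1(y)}$ we can solve $\db_\alpha\phi_0=\chi_\alpha$, with $|\phi_0|$ bounded by a polynomial in $|y|$. The function $h-u\phi_0$ is holomorphic and vanishes on the reduced divisor $X$. So it equals $u\phi_1$, for a holomorphic section $\phi_1$ of $L^{-1}$. Since $\Delta\log|\phi_1|\ge-C$, the mean value inequality and \eqref{log} give
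\begin{equation*}
|\phi_1(y)|\le C\sup_{B_1(y)}|h-u\phi_0|.
\end{equation*}
Hence $\phi=h/u=\phi_0+\phi_1$ is a smooth section of $L^{-1}$ on $\R^4$, it has polynomial growth, and $\db_\alpha\phi=\chi_\alpha$. On $L^{-1}$ we have $\partial_\alpha\db_\alpha=-\nabla^*\nabla-F_{12}-F_{34}$, and $F_{12}+F_{34}=w$ by \eqref{bradlow}. The last equation of \eqref{koszul} therefore becomes
\begin{equation*}
\nabla^*\nabla\phi+(w+|u|^2)\phi=0.
\end{equation*}
By Kato's inequality and (i), $\phi=0$. So $h$ and $\chi_\alpha$ vanish, and $\Phi=0$.\qed

\appendix
\section{Construction of the spheres $M_1$ and $M_2$}\label{app}

In a coordinate chart of $N$, let $M_1$ be the unit sphere of $\{x_4=0\}$ centred at the origin, and let $M_2$ be the unit sphere of $\{x_3=0\}$ centred at $e_1$. Each bounds an embedded 3-ball, and they meet transversally at two points. Near each of these points we choose coordinates in which $M_1$ and $M_2$ are the planes \eqref{planes}. We take a metric $g$ on $N$ which is Euclidean in those coordinates.

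The mean curvature vector $H$ of $M_1\cup M_2$ vanishes near the double points. So there is a smooth function $f$, vanishing near them, with $f=0$ and $2\nabla^\perp f=H$ on both spheres. The spheres are minimal for $e^{2f}g$.

Next let $\zeta_\alpha\ge0$ be a cut-off function supported near a point of $M_\alpha$, positive at that point, and vanishing near the other sphere. We multiply the metric by $\exp\big(2s\sum_\alpha\zeta_\alpha\dist(\cdot,M_\alpha)^2\big)$. The spheres remain minimal, and the second variation of $M_\alpha$ increases by $4s\int\zeta_\alpha|v|^2$. By unique continuation, no non-trivial Jacobi field vanishes on $\{\zeta_\alpha>0\}$. Hence for small $s>0$ the zero eigenvalues of the Jacobi operator become positive, while the others stay away from zero. Both spheres are then non-degenerate.

By the implicit function theorem, every metric close to this one has non-degenerate minimal spheres which are $C^1$-close to $M_1$ and $M_2$. They are embedded, they bound embedded 3-balls, and they meet transversally with tangent planes close to \eqref{planes}.\qed

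\end{document}
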